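\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Local law and localization length for the kicked rotor with random phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quantum kicked rotor with kick strength $k$, with the free rotation between kicks replaced by independent uniform phases. Chirikov, Izrailev and Shepelyansky predicted that the momentum of the rotor diffuses up to a time of order $k^2$ and is then localized on a length of order $k^2$. For the random phase model we prove this prediction up to logarithmic factors. We obtain a local law, delocalization of eigenfunctions, and diffusion at the classical rate, up to the scale $k^2(\log k)^{-C}$. We also prove exponential dynamical localization on the scale $Ck^2$. In two or more dimensions, eigenfunctions are shown to spread over a number of sites that is exponential in a power of $k$.
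\end{abstract}

\maketitle

\section{Introduction}

The kicked rotor is a particle on a circle that receives a kick from the potential $k\cos q$ at every integer time. It is one of the basic models of quantum chaos. In the momentum basis its evolution over one period is $U=DF$. The kick $F$ moves the momentum by about $k$ units, and the diagonal matrix $D$ describes the free rotation. The classical momentum diffuses indefinitely, but Casati, Chirikov, Izrailev and Ford \cite{CCIF} observed numerically that the quantum diffusion stops.

Chirikov, Izrailev and Shepelyansky \cite{CIS} predicted that it stops at a time of order $k^2$, and that the eigenfunctions are localized on a length of order $k^2$; see also \cite{Sh,Iz}. Fishman, Grempel and Prange \cite{FGP} related the effect to Anderson localization by treating the entries of $D$ as independent random phases. This leads to the random phase rotor considered here. A nonrigorous field theory for the rotor was developed in \cite{AZ}.

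Rigorous localization results are available for weak kicks with deterministic phases \cite{Bo}, and for unitary Anderson models with a five-diagonal or nearly diagonal $F$ \cite{HJS}. For large $k$ we are not aware of a proof of either half of the prediction. Much more is known about Hermitian random band matrices, whose scaling theory was modeled on the rotor \cite{CMI}. For band width $W$ in one dimension, delocalization up to the length $W^{2-\epsilon}$ was proved in \cite{YY,ER}, and localization on the length $W^2$ in \cite{Dr}. In higher dimensions, delocalization up to any power of $W$ was proved in \cite{DYYY2,DYYY3}. These proofs use the independence of the entries within the band. The rotor has only one random variable per row, and its hopping is deterministic. In this respect it resembles the Anderson model at weak disorder, for which we refer to \cite{BDH,And}.

Our first result is a local law at distance $k^{-2}(\log k)^{C}$ from the spectrum (Theorem~\ref{thm:local}). It shows that eigenfunctions spread over at least $k^2(\log k)^{-C}$ sites (Corollary~\ref{cor:deloc}). Its proof also gives diffusion at the classical rate up to the time $k^2(\log k)^{-C}$ (Theorem~\ref{thm:diff}). In dimensions $d\ge2$ the eigenfunctions spread over at least of order $\exp(k^{1/10})$ sites.

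Our second result is exponential dynamical localization on the length $Ck^2$ (Theorem~\ref{thm:loc}). Hence the break time and the localization length are both $k^{2+o(1)}$. We do not remove the logarithms from the lower bounds, we do not identify the constant proposed in \cite{Sh}, and we do not treat deterministic phases.

The proof of the local law uses a moment recursion resembling the recursive moment estimate that Lee and Schnelli \cite{LS} introduced for the spectral edge of sparse random matrices. Their self-consistent equation is unstable at the edge. They keep the systematic corrections in the equation, and bound the high moments of the remaining defect by its lower moments. Our self-consistent equation is the diffusion equation, which is unstable on slowly varying functions, and its defect is a matrix. We switch on the phases one at a time. On average, each step is exactly the star--mesh transformation of an electrical network, and unitarity bounds the fluctuation by the energy of the star. To sum these errors we borrow the random elimination order and the normalization by the Laplacian from the work of Kyng and Sachdeva \cite{KS} on approximate Gaussian elimination.

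The proof of localization starts from the same star--mesh identity, which bounds the mean conductance of a wire by its classical value. We combine this bound with the fractional moment method \cite{AM}, in a Hilbert--Schmidt form similar to that of \cite{AENSS}.

Section~\ref{sec:results} contains the model and the results, and Section~\ref{sec:strategy} the strategy. In Section~\ref{sec:network} we collect properties of the scattering matrix. Section~\ref{sec:local} proves the local law and diffusion, assuming the recursive moment estimate, which is proved in Section~\ref{sec:rme}. Localization is proved in Section~\ref{sec:loc}.

\emph{Notational conventions:} The positive constants $c$ and $C$ depend at most on the dimension $d$, unless indicated by a subscript, and may change between occurrences. We write $e_x$ for the coordinate vectors and $\chi_B$ for the coordinate projection onto a set $B$. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm or the operator norm, and $|x|$ is the maximum norm on $\Z^d$. A matrix is symmetric if it equals its transpose.

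\section{Definitions and main results}\label{sec:results}

\subsection{The model}
Let $d\ge1$ and $k\ge1$. Let $F$ be the operator on $\ell^2(\Z^d)$ that acts in Fourier space as multiplication by $\exp(-\ii k\sum_{j=1}^d\cos q_j)$. In terms of Bessel functions,
\[
F_{xy}=\prod_{j=1}^d(-\ii)^{x_j-y_j}J_{x_j-y_j}(k).
\]
It is unitary and symmetric. Let $(\zeta_x)_{x\in\Z^d}$ be independent and uniform on the unit circle. The \emph{random phase rotor} is
\[
U=DF,\qquad D=\operatorname{diag}(\zeta_x).
\]
The same phases are used at every kick, so the state at time $t$ is $U^te_0$.

\subsection{Notation}
For $|z|<1$ we set
\[
G(z)=(1-zU)^{-1},\qquad \eta=1-|z|^2,
\]
and we define the control parameter
\[
\Psi(\eta)=\frac1{\sqrt k}+\frac1{k\sqrt\eta}\quad(d=1),\qquad\qquad
\Psi(\eta)=\frac1k+\frac{\log(1/\eta)}{k^2}\quad(d\ge2).
\]
For $d=1$, the mean square momentum and the diffusion rate on the time scale $1/\eta$ are
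\[
\sigma^2(t)=\E\sum_xx^2|(U^t)_{x0}|^2,\qquad
\cD(\eta)=\eta^2\sum_{t\ge1}(1-\eta)^{t-1}\sigma^2(t).
\]
The random walk with transition probabilities $|F_{xy}|^2$ has variance $k^2t/2$ at time $t$, which corresponds to $\cD=k^2/2$.

\subsection{Main results}

\subsubsection{Local law and delocalization}

\begin{theorem}\label{thm:local}
There are $c,C>0$ with the following property. Let $0<\eta\le1/2$, and let $p\ge C\log(k/\eta)$ be an integer with $p^9\Psi(\eta)\le c$. Then, for all $x,y\in\Z^d$ and all $z$ with $1-|z|^2=\eta$,
\[
\P\big(|G_{xy}(z)-\delta_{xy}|^2>Cp^3\Psi(\eta)\big)\le e^{-p}.
\]
\end{theorem}

\begin{corollary}\label{cor:deloc}
\textup{(i)} Let $d=1$ and $A>0$. For large $k$, with probability at least $1-k^{-A}$, every normalized eigenfunction $\psi$ of $U$ satisfies
\[
\max_{|x|\le k^A}|\psi(x)|^2\le C_A\frac{(\log k)^{18}}{k^2}.
\]
\textup{(ii)} Let $d\ge2$ and $K=\exp(k^{1/10})$. For large $k$, with probability at least $1-1/K$, every normalized eigenfunction $\psi$ of $U$ satisfies $\max_{|x|\le K}|\psi(x)|^2\le8/K$.
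\end{corollary}

\subsubsection{Diffusion up to the break time}

\begin{theorem}\label{thm:diff}
Let $d=1$ and let $k$ be large. Uniformly for $k^{-2}(\log k)^{19}\le\eta\le1/2$,
\[
\cD(\eta)=\frac{k^2}2\Big(1+O\big(\sqrt\eta+(\log k)^4\Psi(\eta)\big)\Big).
\]
\end{theorem}

The relative error tends to zero on all time scales $1\ll1/\eta\le k^2(\log k)^{-19}$.

\subsubsection{Localization}

\begin{theorem}\label{thm:loc}
Let $d=1$. For all $k\ge1$ and $x,y\in\Z$,
\[
\E\sup_{t\in\Z}|(U^t)_{xy}|\le Ck^3e^{-c|x-y|/k^2}.
\]
\end{theorem}

By the RAGE theorem, $U$ therefore has pure point spectrum almost surely. To compare the upper and lower bounds, define the localization length $\ell(k)$ as the least $\ell\ge1$ such that $\E\sup_t|(U^t)_{xy}|\le k^4e^{-|x-y|/\ell}$ for all $x,y$. Any larger fixed power of $k$ in the prefactor would lead to the same conclusion.

\begin{corollary}\label{cor:length}
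For $d=1$ and large $k$,
\[
\frac{k^2}{(\log k)^{11}}\le\ell(k)\le Ck^2,\qquad\quad
\frac{k^4}{4(\log k)^{19}}\le\sup_t\sigma^2(t)\le Ck^4(\log k)^2.
\]
\end{corollary}

\begin{proof}
Theorem~\ref{thm:loc} gives $\ell(k)\le Ck^2$. Splitting the sum that defines $\sigma^2(t)$ at $|x|=C\ell(k)\log k$ gives $\sigma^2(t)\le C\ell(k)^2(\log k)^2$. For $\eta=k^{-2}(\log k)^{19}$, Theorem~\ref{thm:diff} gives $k^2/4\le\cD(\eta)\le\eta\sup_t\sigma^2(t)$. The four bounds follow.
\end{proof}

In particular $\cD(\eta)=o(k^2)$ when $1/\eta\gg k^2(\log k)^2$. The range in Theorem~\ref{thm:diff} is thus optimal up to logarithms.

\section{Strategy and outline of proofs}\label{sec:strategy}

\subsection{Scattering matrices and networks}
Let $V$ be a countable set and $S$ a symmetric unitary operator on $\ell^2(V)$. Attach independent uniform phases $\zeta_i$ to the points of $V$. For finite $J\subset V$, put
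\[
D_J=\sum_{i\in J}\zeta_ie_ie_i^T,\qquad X^J=(S^*-D_J)^{-1}=S(1-D_JS)^{-1}.
\]
We call the sites of $J$ \emph{closed} and the others \emph{open}. The restriction of $X^J$ to the open sites is a unitary scattering matrix. It defines an electrical network with conductances and energy
\[
P^J_{ab}=|X^J_{ab}|^2,\qquad \cE^J(f)=\frac12\sum_{a,b\notin J}P^J_{ab}(f_a-f_b)^2 .
\]
All potentials $f$ are real. The classical network is the one with $J=\emptyset$. Theorems~\ref{thm:local} and~\ref{thm:diff} follow from the next proposition, whose hypothesis involves only the classical random walk.

\begin{proposition}\label{prop:main}
There are absolute constants $c,C>0$ with the following property. Let $I\subset V$ have $N$ elements, and let $P_I=(|S_{ij}|^2)_{i,j\in I}$. Suppose that
\[
\Theta=\sum_{t\ge1}P_I^t
\]
converges and that all its entries are at most $\theta$. Let $p\ge10(1+\log N)$ be an integer with $p^9\theta\le c$. Then
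\begin{equation}\label{eq:main1}
\P\Big(\max_{i,j\in I}|X^I_{ij}|^2>Cp^3\theta\Big)\le e^{-p}.
\end{equation}
Moreover, for finitely supported $f$ on $V\setminus I$, let $\cC(f)$ be the minimum of $\cE^\emptyset$ over all extensions of $f$ to $V$. Then
\begin{equation}\label{eq:main2}
(1-Cp^4\theta)\,\cC(f)-2e^{-p}\|f\|^2\le\E\,\cE^I(f)\le\cC(f).
\end{equation}
\end{proposition}

\subsection{Local law}
In \cite{LS}, the moment $\E|P(m)|^{2p}$ of a self-consistent polynomial is expanded in one matrix entry at a time, and the remainder is bounded by lower moments of $P(m)$. By the Ward identity, the main coefficients of this recursion become small at the edge, which compensates for the instability there.

We close the sites of $I$ in random order. If every step agreed with its mean, the network would evolve by Gaussian elimination of the classical Laplacian $L=1-P_I$. We call the sum of the deviations from these means the \emph{defect}. A bound on its operator norm would not suffice, because $L$ has very small eigenvalues. However, by the Ward identity each deviation annihilates the constants. This lets us run a moment recursion for the defect multiplied by $L^{-1/2}$ on both sides. The recursion requires the entries of $X^J$ to be small. Conversely, a small defect controls the sums $\sum_a|X^J_{ia}|^4$, and these control the variance of the entries. The three estimates close together.

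\subsection{Localization}
The mean conductance of a wire of length $Mk^2$ is at most $1/(4M)$. When wires are joined, their transmission amplitudes multiply, up to resonances in the junctions. A junction contains many sites. Nevertheless, averaging over one common phase shows that it costs only an absolute constant in a fractional moment. For large $M$ this gives exponential decay.

\section{The scattering matrix and its network}\label{sec:network}

The identities in the first lemma are classical; see for instance \cite{Ne}.

\begin{lemma}\label{lem:basic}
Almost surely, $X=X^J$ exists and is symmetric, and its restriction to $V\setminus J$ is unitary. For every $i\in V$,
\begin{equation}\label{eq:ward}
\sum_{a\notin J}|X_{ia}|^2\le1+2|X_{ii}|.
\end{equation}
For $J'\subset J$ and $v\notin J$,
\begin{gather}
X^J=X^{J'}+X^{J'}D_{J\setminus J'}X^J=X^{J'}+X^JD_{J\setminus J'}X^{J'},\label{eq:res}\\
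X^{J\cup\{v\}}_{ij}=X_{ij}+\tau X_{iv}X_{vj},\qquad \tau=\frac{\zeta_v}{1-\zeta_vX_{vv}}.\label{eq:update}
\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{eq:res} is the resolvent identity, and \eqref{eq:update} is the rank-one perturbation formula. Since $\zeta_vX_{vv}\ne1$ almost surely, existence follows by induction. Symmetry is clear. Since $X^{-1}+D_J$ is unitary, we have $(1+XD_J)(1+XD_J)^*=XX^*$. This is the Ward identity
\[
X\chi_{V\setminus J}X^*=1+XD_J+D_J^*X^*.
\]
Its diagonal gives \eqref{eq:ward}. Its restriction to $V\setminus J$, together with symmetry, gives unitarity.
\end{proof}

Thus $P=P^J$ is symmetric and stochastic, and $\cE^J(f)=\langle f,(1-P)f\rangle$ on $\ell^2(V\setminus J)$. For an open site $v$, the energy of the star at $v$ is
\[
Q_v(f)=\min_{u\in\R}\sum_{a\notin J\cup\{v\}}P_{va}(f_a-u)^2 .
\]
Taking $u=f_v$ shows that
\begin{equation}\label{eq:sumQ}
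\sum_{v\notin J}Q_v(f)\le2\,\cE^J(f).
\end{equation}
We write $\E_v$ for the average over $\zeta_v$.

\begin{lemma}\label{lem:mesh}
For bounded $f$ and $v\notin J$,
\begin{equation}\label{eq:mesh}
\E_v\,\cE^{J\cup\{v\}}(f)=\min_{f_v}\cE^J(f).
\end{equation}
In particular, $\E\,\cE^J(f)\le\cE^\emptyset(f)$. Next, suppose that $|X^J_{vv}|\le1/2$, and let $\Delta=P^{J\cup\{v\}}-\E_vP^{J\cup\{v\}}$. Then, for finitely supported $f$ and $g$,
\begin{equation}\label{eq:noise}
\cE^{J\cup\{v\}}(f)=\min_{f_v}\cE^J(f)-\langle f,\Delta f\rangle,\qquad
\langle f,\Delta g\rangle^2\le64\,Q_v(f)\,Q_v(g).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $a$ and $b$ range over the open sites other than $v$. If $|X_{vv}|=1$, then $X_{av}=0$ and \eqref{eq:mesh} is trivial. Otherwise the geometric series for $\tau$ gives $\E_v\tau=0$ and $\E_v|\tau|^2=(1-P_{vv})^{-1}$. By \eqref{eq:update},
\[
\E_vP^{J\cup\{v\}}_{ab}=P_{ab}+\frac{P_{av}P_{vb}}{1-P_{vv}}.
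\]
Since $1-P_{vv}=\sum_aP_{va}$, the energy of the last term is $Q_v(f)$. This proves \eqref{eq:mesh} and the identity in \eqref{eq:noise}.

For the inequality, we have
\[
\langle f,\Delta g\rangle=2\re\Big[\tau\sum_{a,b}(f_aX_{av})\overline{X_{ab}}(X_{vb}g_b)\Big]
+\big(|\tau|^2-\E_v|\tau|^2\big)\sum_aP_{va}f_a\sum_bP_{vb}g_b .
\]
Here $|\tau|\le2$ and $(\overline{X_{ab}})$ is a contraction. So the form is bounded by $8\|f\|_v\|g\|_v$, where $\|f\|_v^2=\sum_aP_{va}f_a^2$, and it extends by continuity to bounded functions. As the difference of two symmetric stochastic matrices, $\Delta$ has zero row and column sums. The extended form therefore vanishes when either argument is constant. Subtracting the best constants from $f$ and $g$ completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:main} and Theorems~\ref{thm:local} and~\ref{thm:diff}}\label{sec:local}

\subsection{Proof of Proposition~\ref{prop:main}}
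We use the following estimate, which is proved in Section~\ref{sec:rme}.

\begin{lemma}[Recursive moment estimate]\label{lem:rme}
Let $(Y_j)_{j\ge0}$ be a martingale of real symmetric $m\times m$ matrices with $Y_0=0$ and increments $\Xi_j=Y_{j+1}-Y_j$. Suppose that $\|\Xi_j\|\le b$ and that the conditional expectation of $\Xi_j^2$ has norm at most $\sigma_j^2$, where $b$ and $\sigma_j$ are deterministic. Then, for every integer $p\ge1$,
\begin{equation}\label{eq:rme}
\E\Tr Y_{j+1}^{2p}\le\E\Tr Y_j^{2p}+\sigma_j^2\sum_{s=2}^{2p}\binom{2p}{s}b^{s-2}\,\E\Tr|Y_j|^{2p-s}.
\end{equation}
Consequently, with $\sigma^2=\sum_j\sigma_j^2$,
\begin{equation}\label{eq:tail}
\P\big(\|Y_j\|>6(\sqrt p\,\sigma+pb)\big)\le me^{-2p}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $(v_1,\dots,v_N)$ be a uniform ordering of $I$, independent of the phases. We close $v_N,v_{N-1},\dots,v_1$ in turn, so the time $n$ runs down from $N$ to $0$. At time $n$ the open sites in $I$ are $O_n=\{v_1,\dots,v_n\}$. We write $X^{(n)}$ and $\cE_n$ for the objects associated with $J=I\setminus O_n$. Let $\cF_n$ be generated by $(v_j,\zeta_{v_j})_{j>n}$, and let $\E^{(n)}$ be the conditional expectation given $\cF_n$. Under it, $v=v_n$ is uniform on $O_n$ and $\zeta_v$ is uniform on the circle. Note that $\sum_{n\le N}1/n\le p$.

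The matrix $L=1-P_I$ is positive definite, and $L^{-1}=1+\Theta$. We extend functions on $I$ by zero, so that $\cE_N(f)=\langle f,Lf\rangle$ on $\R^I$. Set
\[
\rho_*=C_1p\theta,\qquad\Lambda=C_2p\sqrt{\rho_*},
\]
with absolute constants $C_1,C_2\ge1$ chosen below. We take $c$ small in terms of $C_1$ and $C_2$. Then $\Lambda^3\le\theta\le\Lambda^2$, and $p^2\Lambda$ is as small as we please. The constants $C$ in Steps 2--4 do not depend on $C_1$ or $C_2$.

We define events $A_N\supset\dots\supset A_0$ recursively. On $A_j$, let $\Delta_j$ be the matrix $\Delta$ of Lemma~\ref{lem:mesh} for the closing of $v_j$. Regard it as a form on $\R^I$, and define the normalized defect
\[
Y_n=L^{-1/2}\Big(\sum_{j>n}\mathbf 1_{A_j}\Delta_j\Big)L^{-1/2}.
\]
Put $\rho_i^{(n)}=\sum_{a\in O_n}|X^{(n)}_{ia}|^4$. Let $A_n\in\cF_n$ be the event that
\begin{equation}\label{eq:good}
\|Y_l\|\le\frac1p,\qquad\max_{i\in I}\rho^{(l)}_i\le\rho_*,\qquad\max_{i,j\in I}|X^{(l)}_{ij}|\le\Lambda\qquad\text{for all }l\ge n.
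\end{equation}
The event $A_N$ always holds, since $|S_{ij}|^2\le\theta$ for $i,j\in I$.

\emph{Step 1: Comparison of energies.} We have $\cE_j(f)=\min_{f_{v_j}}\cE_j(f)+R_j(f)$, where $R_j(f)\ge0$ vanishes when $f_{v_j}$ is the weighted average of $f$ over the other open sites. On $A_{n+1}$, \eqref{eq:noise} gives
\[
\cE_n(f)+\sum_{j>n}R_j(f)=\langle f,L^{1/2}(1-Y_n)L^{1/2}f\rangle,\qquad f\in\R^I.
\]
Given $f$ on $O_n$, we can choose $f_{v_{n+1}},f_{v_{n+2}},\dots$ successively so that every $R_j(f)$ vanishes. Hence, if $\|Y_n\|\le1$, then for $f\in\R^I$ and $g\in\R^{O_n}$,
\begin{align}
\cE_n(f)&\le2\langle f,Lf\rangle,\label{eq:upper}\\
\cE_n(g)&\ge(1-\|Y_n\|)\min_{f|_{O_n}=g}\langle f,Lf\rangle\ge(1-\|Y_n\|)\big(\|g\|^2-\langle g,\Theta g\rangle\big).\label{eq:lower}
\end{align}
For the last inequality, the minimum equals $\langle g,B^{-1}g\rangle$, where $B>0$ is the restriction of $1+\Theta$ to $O_n$, and $B^{-1}\ge2-B$. Both bounds also hold for $n=N$.

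\emph{Step 2: The defect.} In Steps 2--4 we consider the step from $n$ to $n-1$ on $A_n$, and write $X=X^{(n)}$ and $P_{ab}=|X_{ab}|^2$. Let $W$ be the diagonal matrix on $\R^I$ with entries $P_{va}\mathbf 1(a\in O_{n-1})$. Since $\|W\|\le\Lambda^2$ and $\Tr W\le1$,
\[
\|W^{1/2}(1+\Theta)W^{1/2}\|\le\Lambda^2+\theta\le2\Lambda^2.
\]
It follows that
\begin{equation}\label{eq:lev}
Q_v(f)\le\langle f,Wf\rangle\le2\Lambda^2\langle f,Lf\rangle,\qquad f\in\R^I.
\end{equation}
The increment $\Xi=L^{-1/2}\Delta_nL^{-1/2}$ has conditional mean zero. By \eqref{eq:noise} and \eqref{eq:lev},
\[
\|\Xi g\|^2\le128\Lambda^2Q_v(L^{-1/2}g),\qquad\|\Xi\|\le16\Lambda^2.
\]
We average the first bound over $v\in O_n$ and use \eqref{eq:sumQ} and \eqref{eq:upper}. This gives $\|\E^{(n)}\Xi^2\|\le C\Lambda^2/n$. By Lemma~\ref{lem:rme}, outside an event of probability $N^2e^{-2p}$,
\begin{equation}\label{eq:Ybound}
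\max_n\|Y_n\|\le Cp\Lambda\le1/p.
\end{equation}

\emph{Step 3: Fourth moments of the rows.} Fix $i\in I$, and put $w_a=|X_{ia}|^2$ for $a\in O_n$. Then $\|w\|^2=\rho_i^{(n)}$ and $w_a\le\Lambda^2$, and $\sum_aw_a\le2$ by \eqref{eq:ward}. For complex $x$ and $u$,
\[
|x+u|^4\le|x|^4+4|x|^2\re(\bar xu)+8|x|^2|u|^2+3|u|^4.
\]
Hence \eqref{eq:update} gives $\rho_i^{(n-1)}-\rho_i^{(n)}\le\xi_n$, where
\[
\xi_n=4\re\Big[\tau X_{iv}\sum_{a\in O_n\setminus\{v\}}X_{va}w_a\overline{X_{ia}}\Big]+32\,w_v(Pw)_v+48\Lambda^2w_v^2 .
\]
On $O_n$, the matrix $X$ with its diagonal removed has norm at most $2$, and $P$ has norm at most $1$. Therefore
\[
\sum_{v\in O_n}\sup_{\zeta_v}\xi_n^2\le C\Lambda^2\sum_aw_a^3+C\Lambda^4\|w\|^2\le C\Lambda^6.
\]
Thus $|\xi_n|\le C\Lambda^3$ and $\E^{(n)}\xi_n^2\le C\Lambda^6/n$.

The first term of $\xi_n$ has mean zero. For the second, \eqref{eq:lower} gives
\[
\langle w,Pw\rangle=\|w\|^2-\cE_n(w)\le\|w\|^2/p+4\theta.
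\]
Since $\Lambda^2\le1/p$, we obtain $\E^{(n)}\xi_n\le(C/n)(\theta+\rho_i^{(n)}/p)$.

Apply Lemma~\ref{lem:rme} with $m=1$ to the increments $\mathbf 1_{A_n}(\xi_n-\E^{(n)}\xi_n)$. Outside an event of probability $N^2e^{-2p}$, for all $i$ and $n$, we have on $A_{n+1}$
\[
\rho_i^{(n)}\le\theta+Cp\Lambda^3+\sum_{j>n}\frac Cj\Big(\theta+\frac{\rho_i^{(j)}}p\Big).
\]
Since $\Lambda^3\le\theta$, the discrete Gronwall inequality gives $\rho_i^{(n)}\le Cp\theta$ there. We choose $C_1$ to be this constant $C$.

\emph{Step 4: The entries.} For $i,j\in I$, the increment $\tau X_{iv}X_{vj}$ has conditional mean zero and modulus at most $2\Lambda^2$. Its conditional second moment is at most
\[
\frac4n\sum_{v\in O_n}|X_{iv}|^2|X_{jv}|^2\le\frac{4\rho_*}n.
\]
Multiply it by $\mathbf 1_{A_n}$, and apply Lemma~\ref{lem:rme} to the real and imaginary parts. Outside an event of probability $2N^3e^{-2p}$, for all $i,j,n$, we have on $A_{n+1}$
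\[
|X^{(n)}_{ij}|\le Cp\sqrt{\rho_*}+Cp\Lambda^2\le\Lambda,
\]
provided $C_2=2C$.

Outside the three exceptional events, Steps 2--4 show that $A_{n+1}$ implies $A_n$ for every $n$. Hence $\P(A_0^c)\le4N^3e^{-2p}\le e^{-p}$, which proves \eqref{eq:main1}.

\emph{Step 5: The mean energy.} The upper bound in \eqref{eq:main2} follows from Lemma~\ref{lem:mesh}. For the lower bound, let $\cC_n$ be the minimum of $\cE_n$ over all extensions of $f$ to $O_n$. Then $\cC_N=\cC(f)$, $\cC_0=\cE^I(f)$, and $0\le\cC_n\le2\|f\|^2$.

On $A_n$, let $h$ be the minimizer. Its restriction also minimizes the form $\min_{h_v}\cE_n(h)$. So \eqref{eq:noise} gives, for $g\in\R^{O_{n-1}}$,
\[
\cE_{n-1}(h+g)=\cC_n-\langle h,\Delta_nh\rangle-2\langle h,\Delta_ng\rangle+\cE_{n-1}(g).
\]
On $A_n$ we have $\|Y_{n-1}\|\le1/p+16\Lambda^2\le1/2$. The value of $Q_v(g)$ does not depend on how $g$ is extended to $I$. Hence \eqref{eq:lev} and \eqref{eq:lower} give $Q_v(g)\le4\Lambda^2\cE_{n-1}(g)$. Using \eqref{eq:noise} and minimizing over $g$, we find
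\[
\cC_{n-1}\ge\cC_n-\langle h,\Delta_nh\rangle-C\Lambda^2Q_v(h).
\]
By \eqref{eq:sumQ}, $\E^{(n)}\cC_{n-1}\ge(1-C\Lambda^2/n)\,\cC_n$ on $A_n$. Therefore
\[
\E[\cC_{n-1}\mathbf 1_{A_{n-1}}]\ge(1-C\Lambda^2/n)\,\E[\cC_n\mathbf 1_{A_n}]-2\|f\|^2\,\P(A_n\setminus A_{n-1}).
\]
Iterating this inequality and using $p\Lambda^2\le Cp^4\theta$ proves \eqref{eq:main2}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local} and Corollary~\ref{cor:deloc}}\label{sub:local}
The hypothesis $p^9\Psi\le c$ lets us assume that $k$ is large. Since $U$ and $e^{\ii\alpha}U$ have the same law, we may take $z=r=\sqrt{1-\eta}$. By translation invariance we may take $y=0$.

Let $V$ consist of two copies of $\Z^d$. We call the points of the second copy \emph{leads}. With $F^{1/2}$ denoting the kick of strength $k/2$, set
\[
S=\begin{pmatrix}rF&\sqrt\eta\,F^{1/2}\\ \sqrt\eta\,F^{1/2}&-r\end{pmatrix}.
\]
This operator is symmetric and unitary. Let $R=\lceil(k/\eta)^4\rceil$, and let $I$ be the box $\{|x|\le2R\}$ in the first copy. Then $\log N\le C\log(k/\eta)$.

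We first bound $\Theta$. For $d=1$, the convolution operator $P=(|F_{xy}|^2)$ has symbol
\begin{equation}\label{eq:symbol}
\sum_hJ_h(k)^2e^{\ii h\xi}=J_0\big(2k\sin(\xi/2)\big).
\end{equation}
We have $J_0(u)=1-u^2/4+O(u^4)$, and $|J_0(u)|<\min(1,|u|^{-1/2})$ for $u\ne0$. Hence $|J_0(u)|\le(1+cu^2)^{-1/4}$. By Fourier inversion, the entries of $P^t$ are at most $Ck^{-1/2}$ for $t=1,2$, and at most $C/(k\sqrt t)$ for $t\ge3$. For $d\ge2$ the walk has independent coordinates, so the squares of these bounds apply. In all dimensions,
\[
\Theta_{ij}\le\sum_{t\ge1}(1-\eta)^t(P^t)_{ij}\le C\Psi(\eta).
\]
Thus Proposition~\ref{prop:main} applies with $\theta=C\Psi(\eta)$.

Next we remove the box. The blocks of $X^I$ on the first copy and on the leads are
\begin{equation}\label{eq:blocks}
rF(1-rD_IF)^{-1}\qquad\text{and}\qquad -r+\eta F^{1/2}D_I(1-rFD_I)^{-1}F^{1/2}.
\end{equation}
Conjugating $F$ by $e^{\pm x_j}$ shifts $q_j$ by an imaginary unit, and gives an operator of norm $e^{k\sinh1}\le e^{2k}$. Hence, if $B$ is a product of diagonal contractions and at most $t$ factors $F$ or $F^{1/2}$, then
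\begin{equation}\label{eq:speed}
\|\chi_{\{x:\,|x-y|\ge u\}}Be_y\|\le2d\,e^{2kt-u}.
\end{equation}
Expand \eqref{eq:blocks} in powers of $r$. For orders $t\le R/(4k)$, replace the factors $D_I$ by $D$ one at a time and use \eqref{eq:speed}. Bound the higher orders by $r^t$. This shows that replacing $D_I$ by $D$ changes the entries of \eqref{eq:blocks} with $|x|,|y|\le R$ by at most $R^{-10}$. The same splitting gives $|G_{x0}|\le R^{-10}$ for $|x|>R$. Since $G-1=D\cdot rF(1-rDF)^{-1}$, Theorem~\ref{thm:local} follows from \eqref{eq:main1}.

For the corollary, suppose that $U\psi=e^{\ii\vartheta}\psi$, and that $z=re^{\ii\alpha}$ with $|\alpha+\vartheta|\le\eta$. By the spectral theorem,
\[
2\re G_{xx}(z)-1=\eta(G^*G)_{xx}\ge\frac{|\psi(x)|^2}{4\eta}.
\]
So if $|G_{xx}-1|\le1/2$ on a grid of $\lceil2\pi/\eta\rceil$ equally spaced angles, then $|\psi(x)|^2\le8\eta$ for all normalized eigenfunctions. Take a union bound over the grid and over $x$. For (i), choose $p=\lceil C_A\log k\rceil$ and $\eta=Cp^{18}/k^2$. For (ii), choose $p=\lceil Ck^{1/10}\rceil$ and $\eta=1/K$. \qed

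\subsection{Proof of Theorem~\ref{thm:diff}}
We keep the setting of Subsection~\ref{sub:local}, with $d=1$, $G=G(r)$ and $p=\lceil C\log k\rceil$. Then $p^9\Psi(\eta)\to0$ uniformly in the stated range. Fix a nonzero real $\varphi\in C_c^\infty(-1,1)$. Put $f_x=\varphi(x/R)$ on the leads, and $f=0$ on the rest of $V\setminus I$. With $\nabla$ the discrete derivative,
\[
\|f\|^2\le CR,\qquad c/R\le\|\nabla f\|^2\le C/R,\qquad\|\nabla^2f\|^2\le C/R^3 .
\]

\emph{The classical energy.} Let $P'=(|(F^{1/2})_{xy}|^2)$. The potential that equals $h$ on the first copy and $f$ on the leads has energy
\[
\langle h,(1-r^2P)h\rangle-2\eta\langle h,P'f\rangle+\eta\|f\|^2.
\]
We use \eqref{eq:symbol} and the bounds $u^2/4-u^4/64\le1-J_0(u)\le u^2/4$. The choice $h=f$ gives $\cC(f)\le(k^2/4)\|\nabla f\|^2$. Minimizing over all $h\in\ell^2(\Z)$, and using that $P'$ is a contraction commuting with $P$, gives
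\[
\cC(f)\ge\big\langle f,\big(\eta-\eta^2(1-r^2P)^{-1}\big)f\big\rangle\ge r^2\langle f,(1-P)f\rangle-\eta^{-1}\|(1-P)f\|^2 .
\]
Hence $\cC(f)=(k^2/4)\|\nabla f\|^2(1+O(\eta))$.

\emph{The quantum energy.} With $D$ in place of $D_I$, the lead block in \eqref{eq:blocks} is the unitary operator
\[
T=-r+\frac\eta rF^{1/2}(G-1)F^{-1/2}.
\]
Therefore $\cE^I(f)=\|f\|^2-\sum_{x,y}f_xf_y|T_{xy}|^2+O(R^{-8})=\frac12\|[f,T]\|_{\HS}^2+O(R^{-8})$. Write $F^{-1/2}fF^{1/2}=f+A$. Then \eqref{eq:main2} becomes
\begin{equation}\label{eq:comm}
\frac{\eta^2}{r^2}\,\E\|[f+A,G]\|_{\HS}^2=\frac{k^2}2\|\nabla f\|^2\big(1+O(\eta+p^4\Psi)\big).
\end{equation}

Rotation invariance of the law of $U$ gives
\[
\E\,GG^*=\E\,G^*G=\eta^{-1},\qquad\E|G_{h0}|^2=\sum_{t\ge0}r^{2t}\,\E|(U^t)_{h0}|^2.
\]
Since $\|A\|_{\HS}^2=2\langle f,(1-P')f\rangle\le k^2\|\nabla f\|^2$, the first identity yields
\[
\eta^2\,\E\|[A,G]\|^2_{\HS}\le4\eta k^2\|\nabla f\|^2.
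\]
Next, $\sum_x(f_{x+h}-f_x)^2=h^2\|\nabla f\|^2+O(h^4\|\nabla^2f\|^2)$, and $\sum_hh^4\,\E|G_{h0}|^2\le Ck^4\eta^{-5}$ by \eqref{eq:speed}. Translation invariance and the second identity thus give
\[
\frac{\eta^2}{r^2}\,\E\|[f,G]\|_{\HS}^2=\|\nabla f\|^2\big(\cD(\eta)+O(k^2\eta)\big).
\]
The theorem follows from \eqref{eq:comm} and the triangle inequality for the norm $(\E\|\cdot\|_{\HS}^2)^{1/2}$. \qed

\section{Recursive moment estimate: Proof of Lemma~\ref{lem:rme}}\label{sec:rme}

The trace inequality below is of a kind that is standard in matrix concentration; see for instance \cite{BvH}. The conclusion \eqref{eq:tail} is a form of the matrix Freedman inequality \cite{Tr}.

Write $Y=Y_j$ and $\Xi=\Xi_j$, and expand $\Tr(Y+\Xi)^{2p}$. The terms linear in $\Xi$ have mean zero. For $s\ge2$ there are $\binom{2p}s$ terms with $s$ factors $\Xi$. Each has the form $\Tr\prod_{i=1}^s(Y^{a_i}\Xi)$, where $\sum_ia_i=a=2p-s$. We claim that
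\begin{equation}\label{eq:word}
\Big|\Tr\prod_{i=1}^s(Y^{a_i}\Xi)\Big|\le b^{s-2}\Tr\big(|Y|^a\Xi^2\big).
\end{equation}
This is clear for $a=0$. Otherwise put $\alpha_i=a_i/a$, with cyclic indices. Since $s\ge2$, we have $\alpha_i+\alpha_{i+1}\le1$. So the $i$-th factor $\Xi$ can be written as $|\Xi|^{\alpha_i}B_i|\Xi|^{\alpha_{i+1}}$ with $\|B_i\|\le b^{1-\alpha_i-\alpha_{i+1}}$. By H\"older's inequality for Schatten norms, the left side of \eqref{eq:word} is at most
\[
b^{s-2}\prod_{i:\,a_i>0}\big\||\Xi|^{\alpha_i}|Y|^{a_i}|\Xi|^{\alpha_i}\big\|_{1/\alpha_i}.
\]
The Lieb--Thirring inequality \cite{Ar} states that $\Tr(ABA)^q\le\Tr A^qB^qA^q$ for $A,B\ge0$ and $q\ge1$. It bounds the $i$-th norm by $(\Tr|Y|^a\Xi^2)^{\alpha_i}$, which proves \eqref{eq:word}. Taking conditional expectations gives \eqref{eq:rme}.

To solve the recursion, define $u_j\ge0$ by $u_j^{2p}=m^{-1}\E\Tr Y_j^{2p}+(2pb)^{2p}$. Then
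\[
m^{-1}\E\Tr|Y_j|^{2p-s}\le u_j^{2p-s},\qquad\binom{2p}sb^{s-2}\le\frac{4p^2u_j^{s-2}}{s!}.
\]
Hence \eqref{eq:rme} gives
\[
u_{j+1}^{2p}\le u_j^{2p}+4p^2\sigma_j^2u_j^{2p-2}\le(u_j^2+4p\sigma_j^2)^p.
\]
Thus $u_j\le2pb+2\sqrt p\,\sigma$, and \eqref{eq:tail} follows from Markov's inequality. \qed

\section{Localization: Proof of Theorem~\ref{thm:loc}}\label{sec:loc}

In this section $V=\Z$, $S=F$ and $s=1/4$. The conjugation used for \eqref{eq:speed} gives $|F_{xy}|\le e^{2k-|x-y|}$. In particular,
\begin{equation}\label{eq:Ftail}
|F_{xy}|\le e^{-|x-y|/2}\qquad\text{for }|x-y|\ge4k.
\end{equation}

\begin{proposition}\label{prop:frac}
There is an absolute constant $M$ such that, with $L=\lceil Mk^2\rceil$, for every finite $J\subset\Z$, every $y\notin J$ and every $x$,
\[
\E|X^J_{xy}|^s\le Ck\,e^{-|x-y|/(2L)}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
We follow the second moment argument of \cite{Gr,HJS}. The function $z\mapsto[F(1-zD_JF)^{-1}]_{xy}$ is rational, and it is bounded by $(1-|z|)^{-1}$ in the unit disc. Its poles on the circle are therefore simple, so it belongs to the Hardy space $H^s$. By subharmonicity and rotation invariance, the bound of Proposition~\ref{prop:frac} holds for this function at every $|z|<1$.

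Let $J$ increase to $\Z\setminus\{y\}$, and let $D'$ be $D$ with its entry at $y$ replaced by zero. The vector $u=(1-zD'F)^{-1}e_y$ satisfies $u=e_y+zD'Fu$. Hence $\E|u_x|^s\le Cke^{-|x-y|/(2L)}$ and $\|u\|\ge1$. With $\gamma=z(Fu)_y$, we also have
\[
1-|\gamma|^2=\eta\|u\|^2,\qquad Ge_y=\frac u{1-\zeta_y\gamma}.
\]
Consequently $\eta\,\E_y|G_{xy}|^2=|u_x|^2/\|u\|^2\le|u_x|^s$, and so
\begin{equation}\label{eq:second}
\eta\,\E|G_{xy}(z)|^2\le Cke^{-|x-y|/(2L)}.
\end{equation}
For $z=re^{\ii\alpha}$ we have $\eta G^*G=\sum_{t\in\Z}r^{|t|}e^{\ii t\alpha}U^t$. Therefore
\[
\sup_tr^{|t|}|(U^t)_{xy}|\le\int_0^{2\pi}\eta\sum_w|G_{wx}||G_{wy}|\,\frac{\mathrm d\alpha}{2\pi}.
\]
By \eqref{eq:second} and the Cauchy--Schwarz inequality, the expectation of the right side is at most $CkLe^{-|x-y|/(8L)}$. Letting $r\uparrow1$ proves the theorem.
\end{proof}

\subsection{Averaging over phases}
If $a\in J$, then \eqref{eq:update} gives $X^Je_a=X^{J\setminus\{a\}}e_a/(1-\gamma\zeta_a)$, where $|\gamma|\le1$ and $\gamma$ does not depend on $\zeta_a$. Hence
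\begin{equation}\label{eq:column}
\|\chi_{\Z\setminus J}X^Je_a\|\le|1-\gamma\zeta_a|^{-1},\qquad\E_a|1-\gamma\zeta_a|^{-2s}\le C.
\end{equation}
Opening first $b$ and then $a$ in this way, we obtain for all $a$ and $b$
\begin{equation}\label{eq:apriori}
\E_a\E_b|X^J_{ab}|^s\le C.
\end{equation}

\begin{lemma}\label{lem:avg}
\textup{(i)} If $a\in J$, and if $\gamma$ satisfies $|\gamma|\le1$ and does not depend on $\zeta_a$, then
\[
\E_a\big[|X^J_{by}|^s|1-\gamma\zeta_a|^{-s}\big]\le C\,\E_a|X^J_{by}|^s.
\]
\textup{(ii)} Let $K$ be a contraction on a finite-dimensional Hilbert space, $w$ a vector in that space, and $T$ a linear map from it to another Hilbert space. If $\omega$ is uniform on the unit circle, then
\[
\E\|T(1-\omega K)^{-1}w\|^s\le C\|T\|_{\HS}^s\|w\|^s,
\]
where $C$ does not depend on the dimensions.
\end{lemma}

\begin{proof}
(i) By \eqref{eq:update}, $X^J_{by}=(\alpha+\beta\zeta_a)/(1-\gamma'\zeta_a)$ with $|\gamma'|\le1$. By the Cauchy--Schwarz inequality, the left side is at most $C(|\alpha|+|\beta|)^s$. On the other hand, subharmonicity gives
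\[
2^s\,\E_a|X_{by}^J|^s\ge\E_a|\alpha+\beta\zeta_a|^s\ge\max(|\alpha|,|\beta|)^s.
\]

(ii) The function $h(\omega)=\langle u,(1-\omega K)^{-1}u\rangle$ has nonnegative real part in the disc. The mean value property for $\re h^s$ and Fatou's lemma give Kolmogorov's bound $\E|h(\omega)|^s\le\|u\|^{2s}/\cos(\pi s/2)$. By polarization and scaling,
\[
\E|\langle u,(1-\omega K)^{-1}w\rangle|^s\le C\|u\|^s\|w\|^s .
\]
Now take $u=(T^*T)^{1/2}g$, with $g$ a standard complex Gaussian vector, and average over $g$. Since $\E|\langle u,w'\rangle|^s=c\|Tw'\|^s$ for every $w'$, and $\E\|u\|^s\le\|T\|_{\HS}^s$, the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:frac}}
Take $M\ge16$. Fix $J$ and $y\notin J$, and set
\[
Z_m=X^{J\cap(m,\infty)},\qquad\phi(m)=\E\|\chi_{(-\infty,m]}Z_me_y\|^s,\qquad\Phi(m)=e^{1-(y-m)/(2L)}.
\]
We prove $\phi\le\Phi$ by downward induction. Unitarity gives $\phi\le1$, so the claim holds on $[y-2L,\infty)$. Let $m<y$, and assume that it holds on $[m,\infty)$. We must show that $\phi(m-2L)\le\Phi(m)/e$.

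\emph{Step 1: Two consequences of the hypothesis.} For $l\le m<b$, \eqref{eq:res} gives
\begin{equation}\label{eq:cut}
(Z_l)_{by}=(Z_b)_{by}+\sum_{a\in J\cap(l,b]}(Z_l)_{ba}\zeta_a(Z_b)_{ay}.
\end{equation}
The matrix $Z_b$ depends on neither $\zeta_a$ nor $\zeta_b$. By \eqref{eq:apriori},
\begin{equation}\label{eq:point}
\E|(Z_l)_{by}|^s\le C(b-l)\Phi(b).
\end{equation}
We also have $(Z_m)_{ay}=F_{ay}+\sum_{b\in J,\,b>m}F_{ab}\zeta_b(Z_m)_{by}$. Use \eqref{eq:Ftail}, \eqref{eq:point}, $\Phi(y)\ge1$ and $\Phi(b)=\Phi(m)e^{(b-m)/(2L)}$. For $u\ge4k$ this yields
\begin{equation}\label{eq:far}
\sum_{a\le m-u}\E|(Z_m)_{ay}|^s\le Ce^{-u/8}\Phi(m).
\end{equation}

\emph{Step 2: The wire.} Define the wire, the junction, and the transmission matrix by
\[
W=J\cap(m-2L,m-L],\qquad B=J\cap(m-L,m],\qquad T=\chi X^W\chi_B,
\]
where $\chi=\chi_{(-\infty,m-2L]}$. Let $f$ equal $0$ up to $m-2L$, equal $1$ from $m-L$ on, and be linear in between. By Lemma~\ref{lem:mesh},
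\begin{equation}\label{eq:ohm}
\E\|T\|^2_{\HS}\le\E\,\cE^W(f)\le\cE^\emptyset(f)\le\frac1{2L}\sum_hh^2J_h(k)^2=\frac{k^2}{4L}\le\frac1M .
\end{equation}
Write $Z=Z_{m-2L}$. By \eqref{eq:res},
\begin{equation}\label{eq:split}
\chi Ze_y=TD_BZe_y+\sum_{b\in J\cup\{y\},\,b>m}c_b\,\chi X^We_b,
\end{equation}
where $c_y=1$, and $c_b=\zeta_bZ_{by}$ for $b\in J$.

\emph{Step 3: Jumps over the junction.} We have $X^We_b=Fe_b+\sum_{a\in W}\zeta_aF_{ab}X^We_a$. For $b>m$, \eqref{eq:Ftail} and \eqref{eq:column} give
\[
\|\chi X^We_b\|\le Ce^{-(b-m+L)/2}\Big(1+\sum_{a\in W}|1-\gamma_a\zeta_a|^{-1}\Big),
\]
where $|\gamma_a|\le1$ and $\gamma_a$ does not depend on $\zeta_a$. By Lemma~\ref{lem:avg}(i) and \eqref{eq:point}, the $s$-th moment of the norm of the sum in \eqref{eq:split} is at most
\[
CL\sum_{b>m}e^{-(b-m+L)/8}(b-m+2L)\Phi(b)\le CL^2e^{-L/8}\Phi(m).
\]

\emph{Step 4: Passage through the junction.} Let $Z'=X^{W\cup(J\cap(m,\infty))}$, for which $B$ is open. By \eqref{eq:res},
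\[
\chi_BZe_y=(1-\chi_BZ'D_B)^{-1}w,\qquad w=\chi_BZ'e_y .
\]
The operator $\chi_BZ'D_B$ is a contraction. The law of $D_B$ is invariant under multiplication by a common phase, and $T$, $Z'$ and $w$ do not depend on $D_B$. So Lemma~\ref{lem:avg}(ii) gives
\[
\E\|TD_BZe_y\|^s\le C\,\E\big[\|T\|_{\HS}^s\|w\|^s\big].
\]
Another use of \eqref{eq:res} gives
\[
w=\chi_BZ_me_y+\sum_{a\in W}\zeta_a(Z_m)_{ay}\,\chi_BZ'e_a .
\]
Condition on the phases to the right of $m$. This fixes $Z_m$ and does not affect the law of $T$. By the Cauchy--Schwarz inequality, \eqref{eq:column}, \eqref{eq:ohm} and \eqref{eq:far},
\[
\E\big[\|T\|_{\HS}^s\|w\|^s\big]\le CM^{-1/8}\Big(\phi(m)+\sum_{a\in W}\E|(Z_m)_{ay}|^s\Big)\le CM^{-1/8}\Phi(m).
\]
Together with Step 3, this shows that
\[
\phi(m-2L)\le C\big(M^{-1/8}+L^2e^{-L/8}\big)\Phi(m).
\]
Since $L\ge M$, the prefactor is at most $1/e$ when $M$ is a large absolute constant. This completes the induction.

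\emph{Step 5: Conclusion.} Let $x<y$. Use \eqref{eq:cut} with $b=x$ and with $l$ to the left of $J\cup\{x\}$. By \eqref{eq:apriori}, the bound $\phi\le\Phi$, and \eqref{eq:far} with $m=x$ and $u=4k$,
\[
\E|X^J_{xy}|^s\le C\sum_{a\le x}\E|(Z_x)_{ay}|^s\le Ck\,\Phi(x).
\]
The case $x>y$ follows by reflection, and the case $x=y$ by unitarity. \qed

\end{document}
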